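\documentclass{amsart}
\usepackage{amssymb}

\newtheorem*{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pq}{\mathbf{P}_\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[An infinite randomness critical point]
{Contact process in random environment and\\ an infinite randomness critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The real space renormalization group of D.~Fisher predicts activated scaling at the critical point of the strongly disordered contact process: the logarithm of the relaxation time grows as a power of the length. We prove this on $\Z^d$, for every $d\ge1$, when the infection rates are $\exp(-|v-w|^\theta)$ with $\theta$ small and the recovery rates are i.i.d., bounded and broadly distributed. The critical process dies out, and the logarithm of the extinction time of a box of side $L$ is $L^\theta$ times a tight, nondegenerate random factor. Below the critical point the extinction time is polynomial in $L$, with an exponent that diverges at the transition. The proof compares the decimation of slow clusters with the Derrida--Retaux equation.
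\end{abstract}

\maketitle

\section{Introduction}

Fix $d\ge1$, write $|\cdot|$ for the supremum norm on $\Z^d$, and let $f$ be a probability density on $[0,1]$ that is bounded and bounded away from zero. Let $\PP$ be the measure on $[0,1]^{\Z^d}$ that makes the coordinates $\omega_v$ independent with density $f$. Given $\omega$ and parameters $\theta\in(0,1)$, $D\ge1$, $\lambda>0$, let $\Pq$ be the law of the contact process $(\xi_t)_{t\ge0}$, started from $\{0\}$, in which an infected site $v$
\begin{equation}\label{model}
\begin{array}{l}
\text{infects $w\ne v$ at rate } J(|v-w|),\quad J(r):=\exp(-r^\theta),\\[2pt]
\text{recovers at rate } \lambda^{-1}e^{-D\omega_v}.
\end{array}
\end{equation}
The parameter $D$ is the strength of the disorder. We say that the process \textbf{survives} if $\Pq(\xi_t\neq\emptyset\text{ for all }t)>0$. This property of $\omega$ is translation invariant, so it has probability $0$ or $1$. Monotonicity and comparison with homogeneous processes give a $\lambda_c\in(0,\infty)$ such that the process dies out for $\lambda<\lambda_c$ and survives for $\lambda>\lambda_c$.

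The question we study originates in one-dimensional diffusion. By the theorems of Sinai \cite{SI} and Brox \cite{BR}, the logarithm of the time that a particle in a random potential needs to travel a distance $L$ is a random multiple of $L^{1/2}$. A relation of the form $\log(\text{time})\approx L^\psi$ is called \textbf{activated scaling}. Le Doussal, Monthus and Fisher \cite{DMF} analyzed Sinai's model with the renormalization group that Fisher \cite{FI} had developed for the random quantum Ising chain. Cheliotis \cite{CH} justified their analysis by identifying its steps with mergers of the slopes of a Brownian path.

The same renormalization group is believed to describe critical systems that have no potential. The prediction is that it drives the effective disorder to infinity, also when $d\ge2$, and thereby produces activated scaling. This was proposed for the quantum Ising model in \cite{MMHF,KI} and for the contact process in \cite{HIV}, and it is supported by simulations in two and three dimensions \cite{VFM,VO}. For the rates \eqref{model} on the line, Juh\'asz \cite{JU1,JU2} predicted $\psi=\theta$ when $\theta<1/2$. The rigorous work on the contact process in random environment, for instance \cite{BDS,LI,KL,NV}, gives criteria for survival and extinction and describes phases away from the threshold. For the homogeneous process, extinction at the threshold is the theorem of Bezuidenhout and Grimmett \cite{BG}. We know of no proof of activated scaling at a generic critical point in dimension $d\ge2$. (At the percolation threshold of a diluted lattice it has a simpler, geometric cause \cite{VL}.)

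Here we prove the prediction for the model \eqref{model} with small $\theta$, in all dimensions. We use two tools. One is a multiscale analysis, in the tradition of \cite{KL}, that turns Fisher's decimation rules into inequalities for true extinction probabilities. The picture of merging zones of influence is close to that of M\'enard and Singh \cite{MS}. The other is the equation of Derrida and Retaux \cite{DR,CDDS}, whose survival criterion goes back to \cite{CEGM}.

The results are stated below. Section \ref{prelim} introduces the clusters and the lemmata about them, Section \ref{proofs} derives the results from these lemmata, and Section \ref{lemmata} proves the lemmata.

\subsection{Extinction times}

For finite $A\subset\Z^d$, let $T(A)$ be the mean extinction time, given $\omega$, of the process confined to $A$ and started with all of $A$ infected. Put $\Lambda_L=\{0,\dots,L-1\}^d$ and $T_L=T(\Lambda_L)$.

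\begin{theorem}
For every $d\ge1$ there is $\theta_0>0$ such that the following holds for $\theta\le\theta_0$ and $D\ge D_0(d,\theta,f)$.

\textup{(i)} At $\lambda=\lambda_c$ the process dies out,
\begin{equation}\label{tight}
\lim_{u\to\infty}\limsup_{L\to\infty}\PP\Big(\frac{\log T_L}{L^\theta}\notin[1/u,u]\Big)=0,
\end{equation}
and for every $u>0$,
\begin{equation}\label{broad}
\liminf_{L\to\infty}\PP(\log T_L\ge uL^\theta)>0 .
\end{equation}

\textup{(ii)} For every $\lambda<\lambda_c$ we have $\limsup_L \log T_L/\log L<\infty$ a.s. There is $c>0$ such that, for $\lambda<\lambda_c$ close enough to $\lambda_c$,
\begin{equation}\label{zdiv}
\liminf_{L\to\infty}\frac{\log T_L}{\log L}\ge c\,(\lambda_c-\lambda)^{-\theta/d}\qquad\text{a.s.}
\end{equation}
\end{theorem}

Thus the dynamical exponent is finite in the whole subcritical phase and diverges at $\lambda_c$, where $\psi=\theta$. Relations \eqref{tight} and \eqref{broad} immediately give the absence of self-averaging from which the name ``infinite randomness'' comes.

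\begin{corollary}\label{cor1}
At $\lambda_c$, there is no deterministic sequence $(a_L)$ such that $(\log T_L)/a_L\to1$ in probability.
\end{corollary}

Let $P(t)=\EE\,\Pq(\xi_t\ne\emptyset)$ be the averaged survival probability.

\begin{corollary}\label{cor2}
For $\lambda<\lambda_c$ there is $c>0$ such that $P(t)\le t^{-c}$ for large $t$. At $\lambda_c$ we have $P(t)\to0$, but $P(t)\ge c(\log t)^{-d/\theta}$ for some $c>0$ and all large $t$.
\end{corollary}

\subsection{The theorem and the renormalization group}

In Sinai's model the barriers of height $L^{1/2}$ are present in the potential from the start. In \eqref{model} the recovery rates lie between two positive constants and the infection rates decay faster than every power. By part (ii), barriers of height $L^\theta$ are absent for all $\lambda<\lambda_c$. They are created at the critical point by the repeated merging of clusters, as the renormalization group predicts.

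The theorem leaves several things open. Our $\theta_0$ is small and we have not computed it. The nearest neighbor model is not covered, because we need the direct infection rates to control how clusters communicate at every scale. We do not treat the quantum Ising model. Finally, we prove tightness in \eqref{tight}, not convergence, and we do not find the exponent of $\log t$ in $P(t)$.

\section{Preliminaries}\label{prelim}

We use the graphical construction \cite{LI2}, with Poisson arrows and Poisson recovery marks. An infection path moves forward in time, may cross arrows, and meets no recovery mark. Events that assert the absence of certain paths are positively correlated, by Harris' inequality. So are events monotone in the same direction in $\omega$. We also need the following result of \cite{BKKKL}.

\begin{fact}\label{kkl}
There is an absolute $c>0$ with this property. For every event of probability $p$ in a product of $N$ copies of a finite probability space, some coordinate has influence at least $cp(1-p)N^{-1}\log N$. The influence of a coordinate is the probability that the other coordinates do not determine whether the event occurs.
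\end{fact}

Constants are chosen in the following order. We set $\kappa=10^{-4}$, $K_0=4e^{12}$ and $c_*=(2/K_0)^d$. Then we take a large integer $K=K(d)$, a small $\eps$, a small $\theta$, a large integer $L_0$, and last a large $D$. We put
\[
\Delta=d\log K,\qquad M=\eps^{-11/10},\qquad \zeta=\eps^{-1/20},\qquad \gamma=c_1\log(1/\eps),
\]
where $c_1=c_1(d)>0$ is small. The letter $C$ denotes constants that depend only on $d$, and $C_K$ constants that depend only on $d$ and $K$. An $o(1)$ is a quantity that can be made smaller than any prescribed function of $K$ and $\eps$, uniformly in the scale, by taking $\theta$ small and then $L_0$ large. Write
\[
\Gamma_\pm(r)=r^\theta\pm r^{\theta/2}.
\]
For $r\ge L_0$, the factor $\exp(r^{\theta/2})$ absorbs all the constants and powers of $r$ that we meet.

\subsection{Survival criteria}

Let $\pi(A,t)$ be the $\Pq$-probability that no path inside $A$ crosses the time interval $[0,t]$. A superscript $\beta\ge1$ means that all arrow rates are multiplied by $\beta$. This process is the one with parameter $\lambda\beta$, run $\beta$ times faster.

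\begin{lemma}\label{basic}
Let $A$ be finite and $t\le t'$.

\textup{(i)} $1-\pi(A,t')\le \exp(-\lfloor t'/t\rfloor\pi(A,t))$ and $\pi(A,t')\ge\frac14\min\{1,\pi(A,t)t'/t\}$. Also $t(1-\pi(A,t))\le T(A)\le t/\pi(A,t)$.

\textup{(ii)} If $A_1,\dots,A_k$ are disjoint subsets of $A$, then $\pi(A,t)\le\prod_i\pi(A_i,t)$.

\textup{(iii)} $\pi^{\beta+\delta}(A,t')\le \frac{2t'}{t}\big[\pi^\beta(A,t)+\exp(-\delta tJ(\diam A)/2)\big]$.

\textup{(iv)} Consider an event that depends only on the recovery rates in $A$ and is increasing in $\omega$. Multiplying $\lambda$ by $1+\delta$ raises its $\PP$-probability by at most $\|f\|_\infty|A|\delta$.
\end{lemma}

Define
\[
Y^\beta(A,r)=\min\{-\log\pi^\beta(A,e^{\Gamma_+(r)}),\,r^2\},\qquad Y^\beta_\ell=Y^\beta(\Lambda_\ell,\ell).
\]
By (iii), if $r'\ge r\ge\max\{L_0,\diam A\}$, then
\begin{equation}\label{link}
Y^{\beta+r^{-3d}}(A,r')\ge Y^\beta(A,r)-\Gamma_+(r')+\Gamma_+(r)-2 .
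\end{equation}
Taking $t=e^{\Gamma_+(r)}$ and $t'=te^{Y^\beta(A,r)}/8$ in (iii), and using (i), gives
\begin{equation}\label{life}
\log T^{\beta+r^{-3d}}(A)\ge Y^\beta(A,r)\qquad\text{whenever } Y^\beta(A,r)\ge3 .
\end{equation}

The next lemma says that long-lived boxes cannot be too frequent unless the process survives. In part (iii) the value $1$ of the constant is essential.

\begin{lemma}\label{surv}
Let $\ell\ge L_0$.

\textup{(i)} If $\PP(Y_\ell^\beta\ge12\theta\ell^\theta)\ge1/2$, then $\lambda(\beta+3\ell^{-3d})\ge\lambda_c$.

\noindent Suppose now that $\lambda\le\lambda_c(1+\ell^{-2d})$ and $\beta\le1+\ell^{-2d}$.

\textup{(ii)} For integers $1\le k\le\ell^{1/2}$, $\PP\big(Y^\beta_\ell\ge(1+13\theta)(k\ell)^\theta-\ell^\theta\big)\le2k^{-d}$.

\textup{(iii)} Given $\eta\in(0,1)$ there is $b=b(\eta,d)$ such that, for $\theta$ small and $L_0$ large, the variable $\bar x=\min\{M,\,dY^\beta_\ell/(\theta\ell^\theta)\}$ satisfies
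\[
2^d\,\EE\big[(\bar x-b)_+e^{\bar x}\big]\le1+\eta .
\]
\end{lemma}

\subsection{Clusters}

Put
\[
L_n=K^nL_0,\qquad W_n=e^{(L_n/K_0)^\theta},\qquad V_n=e^{\Gamma_+(50L_n)},\qquad u_n=\theta L_n^\theta/d .
\]
The \textbf{$n$-boxes} are the sets $L_ni+\Lambda_{L_n}$, $i\in\Z^d$. Distances between boxes, and diameters of sets of boxes, are measured in the index $i$.

An \textbf{$n$-move} is an infection path stopped at the first instant at which it has lasted time $W_n$, has reached distance at least $L_n$ from its starting site, or has crossed an arrow longer than $L_n$. It is \textbf{long} if it ends with such an arrow, and \textbf{short} otherwise.

\begin{definition}
An $n$-box $B$ is \textbf{good} if
\[
\Pq\big(\text{some short $n$-move starts in }B\times[0,W_n)\big)\le W_n\exp(-(L_n/4)^\theta),
\]
and \textbf{bad} otherwise. We let $q_n$ be the $\PP$-probability that $B$ is bad.
\end{definition}

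Goodness is decreasing in $\omega$ and depends only on $\omega$ in the boxes within distance $1$ of $B$. Join two bad $n$-boxes if their distance is at most $100$, and call the connected components \textbf{$n$-clusters}. A Peierls argument shows that they are finite when $q_n$ is below a constant depending on $d$, which will always be the case.

For an $n$-cluster $S$, let $|S|$ be its number of boxes and $U(S)$ the union of the boxes within distance $20$ of $S$. Its \textbf{anchor} is its lexicographically first box. Its \textbf{level} and its \textbf{overshoot} are
\[
X(S)=\log\inf_{0<t\le V_n}\frac{t}{\pi(U(S),t)},\qquad x(S)=\frac{(X(S)-\log W_n)_+}{u_n}.
\]
We call $S$ \textbf{small} if $\diam S\le3$ and \textbf{moderate} if $\diam S\le K/10$. We call it \textbf{alive} if
\[
x(S)\ge\Delta_n:=(\log W_{n+1}-\log W_n-L_n^{\theta/2})/u_n=\Delta+o(1),
\]
and \textbf{dead} otherwise. The \textbf{parents} of an $(n+1)$-cluster $S'$ are the $n$-clusters that have a box in $U(S')$.

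The decimation rules take the following deterministic form.

\begin{lemma}\label{decim}
\textup{(i)} Let $R$ be the union of the $(n+1)$-boxes within distance $1$ of an $(n+1)$-box $B'$. If $R$ contains no bad $n$-box, or if all its bad $n$-boxes belong to one dead moderate cluster, then $B'$ is good. In particular, $q_{n+1}\le(3K)^dq_n$.

\noindent Let $S'$ be an $(n+1)$-cluster with overshoot $x'$, and let $S_1,\dots,S_k$ be its parents, with overshoots $x_1,\dots,x_k$.

\textup{(ii)} We have $k\ge1$, $|S'|\le C\sum_i(1+|S_i|/K)$, and
\[
K^\theta x'\le\Big(\sum_ix_i-\Delta_n\Big)_++C_K|S'|/u_n .
\]

\textup{(iii)} If $k=1$ and $S_1$ is moderate, then $S_1$ is alive and $S'$ is small.

\textup{(iv)} Let $k=2$ and let $S_1,S_2$ be small, with anchors at distance $j$. Then $100<j\le CK$, and with $j'=\min\{j,K\}-20$,
\[
x'\le\max\{C,\ x_1-\Delta,\ x_2-\Delta,\ x_1+x_2-\Delta-d\log(K_0j')\}+o(1).
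\]

\textup{(v)} The $\Pq$-probability that some $n$-move starts in $B\times[0,W_n)$, for a good $n$-box $B$, is at most $\delta_n:=\exp(-\theta L_n^\theta)$. The probability that a path from $B\times\{0\}$ stays in good $n$-boxes for time $jW_n$ is at most $\delta_n^j$, for $j=1,2,\dots$
\end{lemma}

For a nonnegative function $F$ of a cluster, let $\av{F}_n$ be the expected sum of $F$ over the $n$-clusters anchored at the box $\Lambda_{L_n}$. We write $\av{F;\text{small}}_n$ and so on for the restricted sums. By stationarity, $q_n=\av{|S|}_n$.

\begin{lemma}\label{count}
\textup{(i)} Let $q_n\le1/2$. For distinct finite sets of boxes $S_i$ and functions $F_i\ge0$, put $Z_i=F_i(x(S_i))1\{S_i\text{ is an $n$-cluster}\}$. Then
\[
\EE\prod_iZ_i\le\prod_i(1-q_n)^{-C|S_i|}\,\EE Z_i .
\]

\textup{(ii)} Let $G(x)=\exp(a\min\{x,M'\})$ with $0<a\le u_n/C_K$ and $0<M'\le\infty$. Suppose that $m:=\av{G(x)e^{\gamma|S|/2}}_n\le\eps^{1/2}$, and let $m^*$ be the part of $m$ that comes from clusters that are not small. Then, in $\av{G(K^\theta x)e^{\gamma|S|}}_{n+1}$,
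\begin{itemize}
\item clusters with exactly $k$ parents contribute at most $(\zeta m)^k$;
\item clusters with two parents, not both small, contribute at most $\zeta^2mm^*$;
\item clusters whose only parent is not moderate contribute at most $\eps^2m$.
\end{itemize}
\end{lemma}

We choose $c_1$ so small that, in addition, $e^{\gamma|S|}\le\zeta$ for small $S$. If $S$ is small, then $U(S)$ lies in a cube of side $50L_n$ determined by the anchor, and $\pi(U(S),V_n)\le V_ne^{-X(S)}$. Hence, for $b>0$,
\begin{equation}\label{toY}
\av{1;x\ge b,\text{ small}}_n\le\PP\big(Y_{50L_n}\ge\min\{bu_n-\log(V_n/W_n),\,(50L_n)^2\}\big).
\end{equation}
Say that $\lambda$ is \textbf{$n$-admissible} if $\lambda\le\lambda_c(1+L_{n+1}^{-2d})$. For clusters, Lemma \ref{surv}(iii) becomes the following bound.

\begin{lemma}\label{first}
If $\lambda$ is $n$-admissible and $q_n\le\eps^{1/2}$, then
\[
c_*\av{(x\wedge M-C)_+e^{x\wedge M};\text{\textup{small}}}_n\le1+\kappa/4 .
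\]
\end{lemma}

The size of $D$ matters only in the next lemma.

\begin{lemma}\label{start}
If $D$ is large, then for all $\lambda\le2\lambda_c$ we have $\av{e^{2\gamma|S|}}_0\le e^{-M}\eps^2$, and $x(S)\le C'|S|$ for all $0$-clusters, with $C'$ independent of $\lambda$.
\end{lemma}

\section{Proof of the Theorem and the Corollaries}\label{proofs}

We start with a heuristic, which the proof follows but does not use. A cluster with lifetime $e^X$ infects sites up to distance $\rho=X^{1/\theta}$. By Fisher's rule, two clusters at a distance $r<\min\{\rho_1,\rho_2\}$ merge into one with $X=X_1+X_2-r^\theta$. For small $\theta$ this reads $\rho\approx\rho_1\rho_2/r$. At length $r=e^{t/d}$, let $\nu_t$ be the intensity per unit volume of the overshoots $x=d\log(\rho/r)>0$, each cluster counted with weight $(2\rho)^d$. If the clusters are sparse and independent, then
\begin{equation}\label{DR}
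\partial_t\nu=\partial_x\nu+\tfrac12\,\nu*\nu ,
\end{equation}
which is the Derrida--Retaux equation. The mass $N$ and the first moment $A$ of $\nu_t$ satisfy $A'=N(A-1)$, so $A>1$ should mean survival. This is the content of Lemma \ref{first}.

The danger is that $N$ could grow slowly over many scales until the clusters are no longer sparse. Chains of clusters would then beat direct arrows and \eqref{DR} would fail. We exclude this by finding a set of measures of bounded mass that the flow cannot leave as long as $A$ is at most slightly above $1$.

\subsection{An invariant set}

Let
\[
\varphi(y)=(\kappa+y+y^2)e^{-y},\qquad
\mathcal D(\nu)=-\int\varphi'\,d\nu+\frac12\iint\varphi(y+y')\,\nu(dy)\nu(dy').
\]
This choice of $\varphi$ was suggested by the generating function identities in \cite{CDHLS}.

\begin{lemma}\label{lyap}
If $\nu$ is a finite measure on $[0,\infty)$ with $A:=\int y\,d\nu\le1+\kappa/2$ and $1-\kappa\le\int\varphi\,d\nu\le1$, then $\mathcal D(\nu)\le-\kappa$.
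\end{lemma}

\begin{proof}
Let $F_k=\int y^ke^{-y}d\nu$ and $\Phi=F_1+F_2$. Direct computation gives
\[
\mathcal D(\nu)=\kappa(F_0+F_0^2/2)+F_2-F_1+F_1^2-F_0(1-\Phi).
\]
Put $\alpha=1+\kappa/2$. By Cauchy--Schwarz and the inequality $e^{-2y}\le1-2ye^{-y}$,
\[
F_1^2\le A\int ye^{-2y}d\nu\le A(A-2F_2)\le\alpha^2-2F_2 .
\]
Therefore
\begin{equation}\label{Dbound}
\mathcal D(\nu)\le\kappa(F_0+F_0^2/2)+\alpha^2-1+(1-F_0)(1-\Phi).
\end{equation}

We claim that $F_0\ge5$. Otherwise $\Phi\ge1-6\kappa$, so that
\[
\int y\big(1-(1+y)e^{-y}\big)d\nu=A-\Phi\le7\kappa .
\]
The bracket exceeds $0.004$ for $y\ge0.1$. Hence $\int_{y\ge0.1}y\,d\nu\le0.18$ and $\int_{y<0.1}y\,d\nu\ge0.8$. This gives $F_0\ge8e^{-0.1}>5$, a contradiction.

Since $1-\Phi\ge\kappa F_0$, the right side of \eqref{Dbound} is at most $\kappa F_0(2-F_0/2)+\alpha^2-1$, and this is at most $-\kappa$.
\end{proof}

Define a measure $\nu_n$ by
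\[
\int F\,d\nu_n=\frac{c_*}{\eps}\,\av{e^{x\wedge M}F(\eps(x\wedge M))}_n ,
\]
and put
\[
\Psi_n=\int\varphi\,d\nu_n,\qquad E_n=\av{e^{x\wedge M+\gamma|S|};\text{not small}}_n .
\]

\begin{proposition}\label{inv}
If $\lambda$ is $n$-admissible, then $\Psi_n\le1$, $E_n\le\eps^{8/5}$ and $q_n\le C\eps$.
\end{proposition}

\begin{proof}
The function $g(x)=e^{x\wedge M}\varphi(\eps(x\wedge M))$ is nondecreasing on $[0,\infty)$, and $\Psi_n=c_*\eps^{-1}\av g_n$. We set $g=\kappa$ on the negative axis. Since $g\ge\kappa$, the first two bounds imply $\av1_n\le C\eps$, and hence the third.

For $n=0$ the first two bounds follow from Lemma \ref{start}. Assume that they hold for $n$, and that $\lambda$ is $n$-admissible. We prove them for $n+1$. Let $|\nu_n|$ be the mass of $\nu_n$ and $A_n$ its first moment. We have $|\nu_n|\le\nu_n([0,1])+A_n\le C+A_n$. By Lemma \ref{first}, $A_n\le1+\kappa/4+C\eps|\nu_n|+ME_n$. Hence
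\begin{equation}\label{Abound}
A_n\le1+\kappa/2,\qquad|\nu_n|\le C .
\end{equation}

Apply Lemma \ref{count}(ii) with $a=1$ and $M'=M$. Here $m\le C\zeta\eps+E_n\le\eps^{9/10}$ and $m^*\le\eps^{8/5}$. By Lemma \ref{decim}(iii),
\[
E_{n+1}\le\eps^2m+2(\zeta m)^2\le\eps^{8/5}.
\]
Call an $(n+1)$-cluster \emph{regular} if it has exactly one parent, which is moderate, or exactly two parents, which are small. By the same lemma, the other clusters contribute at most
\[
C\eps^{-1}\big(\eps^2m+\zeta^2mm^*+2(\zeta m)^3\big)\le\eps^{13/10}
\]
to $\Psi_{n+1}$.

The neighborhoods $U(S')$ of distinct $(n+1)$-clusters are far apart, so a moderate cluster is a parent of at most one of them. By Lemma \ref{decim}, a regular cluster satisfies
\[
g(x')\le\sum_{S_i\text{ alive}}g(x_i-\Delta+o(1))+1_{\{k=2\}}\big[g(x_{12})1_{\{x_{12}\ge0\}}+g(C)\big],
\]
where $x_{12}=x_1+x_2-\Delta-d\log(K_0j')+o(1)$. We estimate the three contributions to $\Psi_{n+1}$. In each there is a factor $K^d$, the number of $n$-boxes in an $(n+1)$-box. Put $h=\eps\Delta$ and $y_i=\eps(x_i\wedge M)$, and let $\nu^{\rm d}$ be the mass that dead clusters give to $\nu_n$.

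\emph{Single clusters.} For an alive cluster with $x\le M$,
\[
K^dg(x-\Delta+o(1))\le e^x\big[(\varphi-h\varphi')(\eps x)+Ch^2\big].
\]
For $x>M$ the left side is at most $e^Mh^2$, because $\varphi(\eps M)$ is smaller than any power of $\eps$. The function $\varphi-h\varphi'$ is nonnegative, and it is at least $\kappa/2$ at the points that represent dead clusters. So this contribution is at most
\[
\Psi_n-h\int\varphi'\,d\nu_n-\frac\kappa2\nu^{\rm d}+Ch^2 .
\]

\emph{Mergers.} If $x_{12}\ge0$, then
\[
K^dg(x_{12})\le e^{x_1\wedge M}e^{x_2\wedge M}(K_0j')^{-d}\big[\varphi(y_1+y_2)+Ch\big].
\]
For $x_1+x_2\le M$ this holds because $\varphi$ is Lipschitz, and otherwise because $\varphi(\eps M)$ is negligible. The sum of $(j')^{-d}$ over the possible relative positions of the anchors is at most $2^d(\Delta+C)$. By Lemma \ref{count}(i), the joint intensity of two small clusters is at most $1+C\eps$ times the product of their intensities. Since $c_*=2^dK_0^{-d}$, this contribution is at most
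\[
\frac h2\iint\varphi(y+y')\,d\nu_n\,d\nu_n+C\eps+Ch^2 .
\]

\emph{The term $g(C)$.} It contributes at most $C\eps^{-1}K^{2d}\av1_n^2$. We have $\av{1;\text{alive}}_n\le CK^{-d}\eps$ and $\av{1;\text{dead}}_n\le C\eps\nu^{\rm d}$. So it contributes at most
\[
C\eps+C_K\eps(\nu^{\rm d})^2\le C\eps+\frac\kappa2\nu^{\rm d}.
\]

We add these bounds and use that $K$ is large and $\eps$ is small:
\[
\Psi_{n+1}\le\Psi_n+h\mathcal D(\nu_n)+C\eps+Ch^2+\eps^{13/10}\le\Psi_n+h\big(\mathcal D(\nu_n)+\kappa\big).
\]
If $\Psi_n\ge1-\kappa$, then $\Psi_{n+1}\le\Psi_n$ by \eqref{Abound} and Lemma \ref{lyap}. Otherwise $\Psi_{n+1}\le1-\kappa+Ch\le1$.
\end{proof}

\subsection{A finite size criterion}

From now on all parameters except $\lambda$ are fixed, and the constants $c,a,q_*,p_*$ may depend on them. If a box is bad, Lemma \ref{decim}(i) shows that, within distance $CK$ at the previous scale, there is an alive small cluster or there are two bad boxes at distance at least $3$ from each other. Two such boxes are independent, so
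\begin{equation}\label{rec}
q_{n+1}\le C_K\big(q_n^2+\av{1;\text{alive, small}}_n\big).
\end{equation}

\begin{proposition}\label{fsc}
There is $q_*>0$ with the following property. If $\lambda$ is $n$-admissible and $q_n\le q_*$ for some $n$, then there is $c>0$ such that $q_j\le\exp(-cL_j^\theta)$ for all large $j$.
\end{proposition}

\begin{proof}
We first find $a\in(0,1]$ such that, for all $n$ and all $n$-admissible $\lambda$,
\begin{equation}\label{expm}
\av{e^{ax+\gamma|S|}}_n\le\eps^{1/2}.
\end{equation}
For $n=0$ this follows from Lemma \ref{start} if $a$ is small. Suppose that it holds for $n$, and let $\lambda$ be $(n+1)$-admissible. Lemma \ref{count}(ii) with $M'=\infty$ gives $\av{e^{aK^\theta x}}_{n+1}\le1$. It also shows that, at scale $n+1$, the clusters that are not small contribute at most $3\eps^{9/10}$ to \eqref{expm}. By H\"older's inequality, the small ones contribute at most
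\[
e\zeta q_{n+1}+\zeta\,\av{1;x\ge1/a,\text{ small}}_{n+1}^{\,1-K^{-\theta}} .
\]
The first term is at most $C\eps^{19/20}$. The second tends to $0$ as $a\to0$, uniformly in $n$ and $\lambda$. For large $n$ this follows from \eqref{toY} and Lemma \ref{surv}(ii), and at each fixed scale the overshoot of a small cluster is bounded. So \eqref{expm} holds for small $a$.

Now suppose that $q_n\le q_*$. Put $a_j=aK^{\theta j}/2$ and $\mu_j=\av{e^{a_jx+\gamma|S|/2}}_{n+j}$. By Cauchy--Schwarz and \eqref{expm}, $\mu_0\le q_*^{1/2}$. As long as $\mu_j\le\eps^{1/2}$, Lemma \ref{count}(ii) gives $\mu_{j+1}\le2\zeta\mu_j$.

A cluster whose only parent is moderate is small and has $K^\theta x'\le x_1-\Delta+1$, by Lemma \ref{decim}(ii) and (iii). So we also have
\[
\mu_{j+1}\le\big(K^d\zeta e^{-a_j(\Delta-1)}+\eps^2+2\zeta^2\mu_j\big)\mu_j .
\]
The bracket is at most $1/2$ for $j\ge j_0$, where $j_0$ does not depend on $n$. Choose $q_*$ so that $(2\zeta)^{j_0}q_*^{1/2}\le\eps^{1/2}$. Then $\mu_j\to0$.

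It follows that $q_{n+j}\to0$, and by \eqref{rec} that $q_{n+j+1}\le C_K(q_{n+j}^2+e^{-a_j})$. Since $a_{j+1}/a_j=K^\theta<2$, induction gives $q_{n+j}\le e^{-ca_j}$ for some $c>0$ and all large $j$.
\end{proof}

\textbf{Proof of the Theorem:}
\emph{Extinction.} Suppose that $\liminf q_n<1$. With positive probability the $n$-box of the origin is good for infinitely many $n$. For such an $n$, a path from $(0,0)$ that lasts time $W_n$ begins with a move. So $\Pq(\xi_{W_n}\ne\emptyset)\le\delta_n$ by Lemma \ref{decim}(v), and the process dies out. By Proposition \ref{inv}, this applies to $\lambda=\lambda_c$.

\emph{Slow boxes at $\lambda_c$.} By Lemma \ref{basic}(iv), $q_n$ is continuous in $\lambda$. If $q_n(\lambda_c)<q_*$, then Proposition \ref{fsc} applies to some $\lambda>\lambda_c$ and gives extinction there, which is impossible. Hence $q_n(\lambda_c)\ge q_*$ for all $n$.

Let $p_\ell(\lambda)=\PP(Y_\ell\ge30\theta\ell^\theta)$. For $\lambda\le\lambda_c$, relations \eqref{rec} and \eqref{toY} and Proposition \ref{inv} give
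\[
q_{n+1}\le\tfrac12q_n+C_Kp_{50L_n}.
\]
Here we used that $K$ is large. Consequently there are $p_*,c>0$ such that, for $\lambda\le\lambda_c$,
\begin{equation}\label{many}
\begin{array}{c}
\text{if $q_n\ge q_*$ for all $n$, then for every large $r$}\\
\text{there is $\ell\in[cr,r]$ with $p_\ell(\lambda)\ge p_*$.}
\end{array}
\end{equation}

Take a large $\ell$ with $p_\ell(\lambda_c)\ge p_*$, and let $\lambda_c(1-c\ell^{-d})\le\lambda\le\lambda_c$ with $c$ small. By Lemma \ref{basic}(iv), $p_\ell(\lambda')\ge p_*/2$ for $\lambda'=\lambda/(1+\ell^{-2d})$. Consider a row $R$ of $2^j$ adjacent cubes of side $\ell$, each of which has $Y\ge30\theta\ell^\theta$ at $\lambda'$. Join them two at a time, using \eqref{link} and Lemma \ref{basic}(ii). The lower bounds for $Y$ on rows of $2^i$ cubes obey
\[
y_0=30\theta\ell^\theta,\qquad y_{i+1}=2\big(y_i-\theta(2^i\ell)^\theta\big),
\]
so $y_j\ge25\theta\ell^\theta2^j$. The increments of $\beta$ used here and in \eqref{life} add up to less than $\ell^{-2d}$. Therefore, at parameter $\lambda$,
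\begin{equation}\label{row}
\PP\big(\log T(R)\ge25\theta\ell^\theta2^j\big)\ge(p_*/2)^{2^j}.
\end{equation}

\emph{Part \textup{(i)}.} Fix $j$, and use \eqref{row} with $\ell\in[c2^{-j}L,2^{-j}L]$. With probability bounded away from zero, $\log T_L\ge c2^{j(1-\theta)}L^\theta$, where $c$ does not depend on $j$. This is \eqref{broad}.

The cube $\Lambda_L$ contains $k^d$ disjoint cubes of side $\lfloor L/k\rfloor$. So \eqref{broad} gives $\PP(\log T_L<\lfloor L/k\rfloor^\theta)\le(1-c)^{k^d}$ for large $L$. In the other direction, $\log T_L\le\Gamma_+(L)+Y_L$ when $Y_L<L^2$. So Lemma \ref{surv}(ii) gives $\PP(\log T_L\ge2(kL)^\theta)\le2k^{-d}$ for large $L$. This proves \eqref{tight}.

\emph{Part \textup{(ii)}.} For \eqref{zdiv}, use \eqref{row} with $\ell$ of order $(\lambda_c-\lambda)^{-1/d}$ and with the largest $j$ such that $(p_*/2)^{2^j}\ge L^{-1/2}$. Then $2^j$ is of order $\log L$, and $\Lambda_L$ contains at least $L^{3/4}$ disjoint rows for large $L$. The Borel--Cantelli lemma gives \eqref{zdiv}.

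Next we show that, for $\lambda<\lambda_c$, some $q_n$ is at most $q_*$. We use the symmetrization of Friedgut and Kalai \cite{FK}. If the claim fails, then by \eqref{many} there are arbitrarily large $\ell$ with $p_\ell(\lambda)\ge p_*$. Take an environment of period $2\ell$, with $N=(2\ell)^d$ independent coordinates. Let $\mathcal A$ be the event that some cube $Q$ of side $\ell$ has $Y(Q,\ell)\ge30\theta\ell^\theta$. This event is increasing and translation invariant.

Fix $\lambda'\in(\lambda,\lambda_c)$. Passing from $\lambda$ to $\lambda'$ amounts to adding $s=D^{-1}\log(\lambda'/\lambda)$ to every $\omega_v$. Choose an integer $k\ge2/s$. Replace $\omega_v$ by $(\lceil k\omega_v\rceil+\chi_v)/k$, where the $\chi_v$ are independent Bernoulli variables of parameter $p$. Let $H(p)$ be the resulting probability of $\mathcal A$ at $\lambda$. Then $H(0)\ge p_*$, and $H(1)$ is at most the probability of $\mathcal A$ at $\lambda'$.

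If the other coordinates do not determine $\mathcal A$, then $\chi_v$ is pivotal with conditional probability at least $(\inf f)/k$. All influences are equal, so Russo's formula and Fact \ref{kkl} give
\[
H'\ge ck^{-1}H(1-H)\log N .
\]
Hence, at $\lambda'$, the probability of $\mathcal A$ tends to $1$ along our sequence of $\ell$.

Up to periodicity, each $Q$ lies in one of $2^d$ cubes of side $2\ell$, and in each of these the environment is i.i.d. By Harris' inequality, the probability that $\Lambda_{2\ell}$ contains a cube $Q$ as above also tends to $1$. On that event, \eqref{link} gives $Y^\beta_{2\ell}\ge12\theta(2\ell)^\theta$ with $\beta=1+\ell^{-3d}$. For large $\ell$ this contradicts Lemma \ref{surv}(i).

So Proposition \ref{fsc} applies to every $\lambda<\lambda_c$. Given $L$, take the least $n$ with $cL_n^\theta\ge(d+2)\log L$. With probability at least $1-L^{-2}$, all $n$-boxes that meet $\Lambda_L$ are good. Then Lemma \ref{decim}(v) gives $\pi(\Lambda_L,jW_n)\ge1-L^d\delta_n^j\ge1/2$ for a constant $j$. Thus $T_L\le2jW_n$, which is at most a power of $L$. The Borel--Cantelli lemma finishes the proof. \hfill\qedsymbol

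\medskip

\textbf{Proof of Corollary \ref{cor2}:}
For $\lambda<\lambda_c$ we have $P(W_n)\le q_n+\delta_n\le2\exp(-cL_n^\theta)$ for large $n$, and $\log W_{n+1}\le2L_n^\theta$. This gives the first claim. At $\lambda_c$, extinction gives $P(t)\to0$. Take $L=\lceil(\log4t)^{1/\theta}\rceil$. By \eqref{broad}, with probability at least $c$ we have $T_L\ge4t$, and hence $\pi(\Lambda_L,t)\le1/4$. A union bound over the starting site gives $L^dP(t)\ge3c/4$. \hfill\qedsymbol

\section{Proofs of the lemmata}\label{lemmata}

\textbf{Proof of Lemma \ref{basic}:}
Parts (i) and (ii) follow from the independence of disjoint time intervals and of disjoint sets of sites.

For (iii), cover $[0,t']$ by at most $2t'/t$ intervals $[it/2,it/2+t]$. Suppose that each is crossed by a path in $A$ of the $\beta$-process, and select one such path for each interval. Consecutive paths overlap for time $t/2$. During the overlap either they meet, or the additional independent arrows lead from the first to the second at rate at least $\delta J(\diam A)$. If all consecutive paths are joined, then $[0,t']$ is crossed. A union bound gives (iii). (For related product bounds on extinction times, see \cite{SV}.)

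For (iv), the change of $\lambda$ adds at most $\delta$ to each $\omega_v$. Make this change one site at a time. Given the other coordinates, the event is a half-line in $\omega_v$, so each step adds at most $\|f\|_\infty\delta$. \hfill\qedsymbol

\medskip

\textbf{Proof of Lemma \ref{surv}:}
(i) Let $\ell_j=100^j\ell$, $\beta_0=\beta$, $\beta_{j+1}=\beta_j+\ell_j^{-3d}$, and
\[
r_j=\PP\big(Y^{\beta_j}_{\ell_j}<12\theta\ell_j^\theta\big).
\]
By \eqref{link}, a cube of side $\ell_j$ that satisfies the opposite inequality has $Y^{\beta_{j+1}}(\cdot,\ell_{j+1})\ge7\theta\ell_j^\theta$. Two disjoint such cubes in $\Lambda_{\ell_{j+1}}$ give
\[
Y^{\beta_{j+1}}_{\ell_{j+1}}\ge14\theta\ell_j^\theta\ge12\theta\ell_{j+1}^\theta .
\]
Hence $r_{j+1}\le100r_j^{99}\le r_j^2$, and the $r_j$ are summable.

Put $t_j=\exp\Gamma_+(\ell_{j+1})$. For almost every $\omega$ and all large $j$, the process with $\beta_\infty=\lim\beta_j$ has a path in $\Lambda_{\ell_j}$ crossing $[0,t_j]$, except with probability $\exp(-7\theta\ell_j^\theta)$. Add independent arrows of rates $\ell^{-3d}J$. They join the $j$-th path to the next one during $[t_j/2,t_j]$, except with a summable probability. So there is an infinite path, and $\lambda(\beta_\infty+\ell^{-3d})\ge\lambda_c$.

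For (ii) and (iii), assume first that $\lambda(\beta+\ell^{-2d})<\lambda_c$. The increments of $\beta$ that we use add up to less than $\ell^{-2d}$, so the hypothesis of (i) cannot hold at any stage. We prove the bounds with $k^{-d}$ in place of $2k^{-d}$, and $\eta/2$ in place of $\eta$. The general case follows by multiplying $\lambda$ by $1-5\ell^{-2d}$ and using Lemma \ref{basic}(iv).

(ii) Suppose that the probability exceeds $k^{-d}$. Then, with probability at least $1/2$, the cube $\Lambda_{k\ell}$ contains a cube of side $\ell$ on which the event occurs. In that case \eqref{link} gives $Y_{k\ell}^{\beta+\ell^{-3d}}\ge12\theta(k\ell)^\theta$, contrary to (i).

(iii) Choose a large integer $k$, depending on $\eta$ and $d$, and put $\tau=d\log k$. A sum over the shells of the supremum norm gives, for $k$ large,
\begin{equation}\label{shell}
(2k)^{-d}\sum_{i\ne i'\in\Lambda_k}(|i-i'|+1)^{-d}\ge(1-\eta/16)\tau .
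\end{equation}
Let $x^{(0)}=\bar x$. From independent copies $x_i$, $i\in\Lambda_k$, of $x^{(j)}$, form
\[
x^{(j+1)}=\max\Big\{0,\ \max_ix_i-\tau,\ \max_{i\ne i'}\big(x_i+x_{i'}-d\log(|i-i'|+1)\big)-\tau\Big\}.
\]
This recursion bounds the true one from below. For a single cube, use \eqref{link}. For two cubes of side $r$, use \eqref{link} to pass each of them to the range $(|i-i'|+1)r$, add the results by Lemma \ref{basic}(ii), and then pass to the range $kr$.

Since $x^{(j)}\le2^jM$, for any fixed number of steps we obtain
\[
dY_{k^j\ell}\big/\big(\theta(k^j\ell)^\theta\big)\ge x^{(j)}-o(1),
\]
with a slightly increased $\beta$. The argument for (ii) then gives
\begin{equation}\label{tail}
\PP(x^{(j)}\ge t)\le Ce^{-t}\qquad\text{for all }t\ge0,
\end{equation}
with $C$ independent of $j$, provided that $\theta$ is small for the given number of steps.

Let $b\ge2\tau$ be large, and suppose that $2^d\EE[(\bar x-b)_+e^{\bar x}]>1+\eta/2$. Choose $\mu\in(0,1/2)$, depending only on $M$ and $\eta$, so that $B_0\ge1+\eta/4$, where
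\[
B_j=2^d\EE\big[(x^{(j)}-b)_+e^{(1-\mu)x^{(j)}}\big].
\]
Also put $F_j=2^d\EE[e^{(1-\mu)x^{(j)}};x^{(j)}\ge b]$ and $\rho_j=\PP(x^{(j)}\ge b)$. To bound $B_{j+1}$, we keep only the events that exactly one or exactly two of the $x_i$ are at least $b$. In the second case,
\[
x^{(j+1)}-b\ge x_i+x_{i'}-d\log(|i-i'|+1)-\tau-b\ge(x_i-b)+(x_{i'}-b).
\]
With \eqref{shell}, this gives
\[
B_{j+1}\ge e^{\mu\tau}(1-\rho_j)^{k^d}\big[B_j-\tau F_j+(1-\eta/16)\tau B_jF_j\big].
\]
If $B_j\ge1+\eta/4$, the bracket is at least $B_j(1+\eta F_j/8)$. We have $\rho_j\le Ce^{-b}$ and $\rho_j\le e^{-b/2}F_j$. So, for $b$ large in terms of $k$ and $\eta$ only,
\[
k^d\rho_j\le\tfrac12\min\{1,\eta F_j/8\}.
\]
Then $B_{j+1}\ge e^{\mu\tau}B_j$. On the other hand, \eqref{tail} gives $B_j\le C\mu^{-2}$. This is a contradiction after a number of steps that depends only on $M$, $\eta$ and $d$. \hfill\qedsymbol

\medskip

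\textbf{Proof of Lemma \ref{decim}:}
We drop the index $n$ from $L,W,V$.

\emph{Step 1: chains of moves.} A \emph{block} is a set $B\times[jW,(j+1)W)$ with $B$ an $n$-box. For box indices $i,i'$, put
\[
\ell(i,i')=\max\{L/4,(|i-i'|-2)L\},
\]
and call this the length of a move from box $i$ to box $i'$. Note that $|i-i'|L\le\ell+2L\le9\ell$.

A move that starts in a block ends in the same time slab or the next. A short move has $|i-i'|\le2$. A long move ends with an arrow of length at least $\ell$. So, if box $i$ is good, the probability that there is a move from a given block over $i$ to a given block over $i'$ is at most
\begin{equation}\label{weight}
CL^{2d}We^{-\ell^\theta}.
\end{equation}
For long moves this holds also when box $i$ is bad. The probability that there are successive moves through a prescribed sequence of blocks is at most the product of the bounds \eqref{weight}. To see this, apply the strong Markov property at the earliest time at which the first move can be completed, and iterate.

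Since $L/K_0\le e^{-12}\ell$, we have $W\le\exp((1-11\theta)\ell^\theta)$. Moreover, the sum of $CL^{2d}e^{-2\theta\ell^\theta}$ over the final blocks is at most $\delta_n$. This proves (v), because a path that lasts time $jW$ begins with $j$ successive moves.

Consider a chain of moves whose first and last boxes satisfy $|i-i'|L\ge r\ge3L$. Let $\ell_*$ be the largest length, and let $\ell_1,\ell_2,\dots$ be the others. Then $\ell_*+9\sum\ell_j\ge r-2L$. By concavity,
\[
\Big(\ell_*+9\sum_j\ell_j\Big)^\theta\le\ell_*^\theta+9\theta\sum_j\ell_j^\theta .
\]
So the product of the bounds \eqref{weight} is at most
\[
CL^{2d}W\exp\big(-\max\{\ell_*,r-2L\}^\theta\big)\prod_jCL^{2d}e^{-2\theta\ell_j^\theta}.
\]
Now sum over the position of the longest move in the chain, over its end, and over the other moves. The total weight of all such chains from a given block is at most $CL^{2d}r^{d+1}W\exp(-(r-2L)^\theta)$.

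Call a path \emph{clean} if it visits only good boxes, except that it may begin with an arrow out of a bad box and may end with an arrow into one. Discard such an initial arrow if its length is at most $L$, and otherwise regard it as a long move. The path then splits into successive moves and a final piece that stays within distance $L$ of its start.

Let $t\ge W$ and $r\ge7L$, and let $B$ be any box. Summing over the starting blocks, we find that
\begin{equation}\label{flux}
\Pq\left(\begin{array}{c}\text{a clean path from $B\times[0,t]$ ends at}\\ \text{distance at least $r$ from its start}\end{array}\right)\le t\,e^{-\Gamma_-(r-5L)}.
\end{equation}
Splitting the chain in two at the end of the last move completed by the time of the visit, we find in the same way that
\begin{equation}\label{exc}
\Pq\left(\begin{array}{c}\text{a clean path from $B\times[0,t]$ visits a site at}\\ \text{distance at least $20L$ from both its ends}\end{array}\right)\le tWe^{-2\Gamma_-(15L)}.
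\end{equation}

\emph{Step 2: a product bound.} Let $R$ be a union of $N$ boxes, and let $S_1,\dots,S_k$ be the clusters with a box in $R$. We claim that
\begin{equation}\label{prod}
\pi(R,3V)\ge2^{-N}\prod_i\pi(U(S_i),V)\ge2^{-N}\prod_i\tfrac14\min\{1,Ve^{-X(S_i)}\}.
\end{equation}
The second inequality is Lemma \ref{basic}(i). For the first, require that no path in $U(S_i)$ crosses $[V,2V]$, for each $i$. For each box $B$ of $R$, require also that the following do not occur:
\begin{itemize}
\item the event in \eqref{flux} with $t=3V$ and $r=100L$;
\item the event in \eqref{exc} with $t=3V$;
\item a path from $B\times\{0\}$ or $B\times\{2V\}$ stays in good boxes for time $V$.
\end{itemize}
We have $95^\theta>50^\theta$, and $2\cdot15^\theta>50^\theta+K_0^{-\theta}$ for small $\theta$. So the requirement for $B$ holds with probability at least $1/2$. By Harris' inequality, all the requirements hold together with probability at least the middle term of \eqref{prod}.

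Suppose that they hold and that a path in $R$ crosses $[0,3V]$. It visits a bad box during $[0,V]$ and again during $[2V,3V]$. Between these visits it cannot pass from one cluster to another, and it cannot leave $U(S_i)$ and come back to $S_i$. So it crosses $[V,2V]$ inside one $U(S_i)$. This contradiction proves \eqref{prod}.

\emph{Step 3: part \textup{(i)}.} A short $(n+1)$-move from $B'\times[0,W_{n+1})$ stays in $R$, except possibly for its last site. Suppose that it lasts time $W_{n+1}$. Then it crosses one of two fixed time intervals of length $W_{n+1}/2$. The cluster, if there is one, is dead. So both $V$ and $e^{X}$ are at most $W_{n+1}\exp(-L^{\theta/2})$. By \eqref{prod} and Lemma \ref{basic}(i), this event has probability at most $2\exp(-e^{L^{\theta/2}}/C_K)$.

Otherwise the move reaches distance $L_{n+1}$. The bad boxes of $R$ lie in a set of diameter at most $0.11L_{n+1}$. So the part of the move before its first visit to them, or the part after its last visit, is a clean path with displacement at least $0.4L_{n+1}$. By \eqref{flux}, this has probability at most $C_KW_{n+1}\exp(-\Gamma_-(L_{n+1}/3))$. The two probabilities add up to less than $W_{n+1}\exp(-(L_{n+1}/4)^\theta)$.

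\emph{Step 4: parts \textup{(ii)--(iv)}.} By (i), every box of $S'$ is within distance $1$ of an $(n+1)$-box that meets a parent. A cluster $S$ can be toured by a walk of length at most $200|S|$, so it meets at most $C(1+|S|/K)$ boxes of the next scale. This gives $k\ge1$ and the bound on $|S'|$. Together with (i), it also gives (iii).

Apply \eqref{prod} to $R=U(S')$, for which $k\le N\le C_K|S'|$. Writing $X_i=X(S_i)$, we get
\[
X(S')\le\log V+\sum_i(X_i-\log V)_++C_K|S'| .
\]
Since $W\le V\le W_{n+1}$, this gives (ii).

For (iv), the bounds on $j$ follow from $|S'|\le C$. Put $t=\exp\Gamma_-(j'L)$, so that $3V\le t\le V_{n+1}$. Let $R_i$ be $U(S')$ with the boxes of the other parent removed. By \eqref{prod} and Lemma \ref{basic}(i),
\[
\pi(R_i,t)\ge C_K^{-1}\min\{1,te^{-X_i}\}.
\]
The sites of $S_1$ and $S_2$ are at distance at least $(j-7)L$. By \eqref{flux}, with probability at least $1/2$ no clean path goes from one of them to the other during $[0,t]$. On that event, a crossing in $U(S')$ is a crossing in $R_1$ or in $R_2$. Harris' inequality gives
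\[
X(S')\le\log t+(X_1-\log t)_++(X_2-\log t)_++C_K .
\]
Finally, $\log(t/W)=u_n(d\log(K_0j')+o(1))$ and $\log(W_{n+1}/W)=u_n(\Delta+o(1))$. This proves (iv). \hfill\qedsymbol

\medskip

\textbf{Proof of Lemma \ref{count}:}
(i) We may assume that each $S_i$ is connected and that their mutual distances exceed $100$. Define $Z_i'$ like $Z_i$, but require only that the boxes of $S_i$ are bad and that the other boxes within distance $21$ of $S_i$ are good. Then $Z_i\le Z_i'$, and the $Z_i'$ are independent.

Condition on $\omega$ in $U(S_i)$. This determines $x(S_i)$ and whether the boxes of $S_i$ are bad. The boxes at distance from $22$ to $100$ do not depend on this part of $\omega$, and goodness is decreasing. By Harris' inequality, $\EE Z_i\ge(1-q_n)^{C|S_i|}\EE Z_i'$.

(ii) Note that $q_n\le m$. Write $s_i=|S_i|$. By Lemma \ref{decim}(ii), and since $K$ is large,
\[
G(K^\theta x')e^{\gamma|S'|}\le\prod_iG(x_i)e^{C\gamma+\gamma s_i/4}.
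\]
Join two parents of $S'$ if their distance is at most $CK$. The resulting graph is connected. For given shapes and a given spanning tree, the number of relative positions is at most the product of $CK^ds_is_{i'}$ over the edges. By Cayley's formula, the sum over labelled trees is
\[
(CK^d)^{k-1}\Big(\prod_is_i\Big)\Big(\sum_is_i\Big)^{k-2}.
\]
We divide by $k!$ for the labelling, and multiply by $K^d$ for the change of scale. A given set of parents has at most $\sum s_i$ children, because the sets $U(S')$ are disjoint.

Using (i) and $(\sum s_i)^k/k!\le e^{\sum s_i}$, we see that the contribution of $k$ parents is at most
\[
\big(C_Ke^{C\gamma}\av{G(x)e^{C|S|+\gamma|S|/4}}_n\big)^k\le\big(\tfrac12\zeta\av{G(x)e^{3\gamma|S|/8}}_n\big)^k .
\]
Here we used that $c_1$ and then $\eps$ are small. Any restriction on a parent carries over to the corresponding factor. This proves the first two claims. A cluster that is not moderate has $|S|\ge K/1000$, so $e^{-\gamma|S|/8}\le\eps^3$ when $K$ is large. This proves the third. \hfill\qedsymbol

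\medskip

\textbf{Proof of Lemma \ref{first}:}
Let $\eta=\kappa/20$. Take an integer $k=k(d)\le K$ with $(k-50)^d\ge(1-\eta/2)k^d$, and put $\ell=kL_n$. For $0\le t\le M$, let $N$ be the number of small clusters with $x>t$ that are anchored in the central cube of $(k-50)^d$ boxes of $\Lambda_\ell$.

We have $\EE N\le k^dq_n$, and $\EE N(N-1)\le2(\EE N)^2$ by Lemma \ref{count}(i). Hence
\[
\PP(N\ge1)\ge\EE N(1-\EE N)\ge(1-\eta)k^d\av{1;x>t,\text{ small}}_n .
\]
If $N\ge1$, apply \eqref{link} to the neighborhood $U(S)\subset\Lambda_\ell$ of one of these clusters, with $r=50L_n$ and $r'=\ell$. It gives $\bar x>t-t_0-o(1)$, where $t_0=d\log(K_0k)$ and $\bar x$ is as in Lemma \ref{surv}(iii) with $\beta=1+r^{-3d}$.

Integrate against the derivative of $(t-b-t_0-1)_+e^t$ over $[0,M]$. We obtain
\[
\av{(x\wedge M-b-t_0-1)_+e^{x\wedge M};\text{small}}_n\le\frac{e^{t_0+o(1)}}{(1-\eta)k^d}\,\EE\big[(\bar x-b)_+e^{\bar x}\big].
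\]
Since $c_*e^{t_0}k^{-d}=2^d$, the lemma follows from Lemma \ref{surv}(iii). \hfill\qedsymbol

\medskip

\textbf{Proof of Lemma \ref{start}:}
Take a small $\sigma>0$, and put $\lambda_0=e^{-D(1-\sigma)}$. Choose $\ell\ge L_0$ so that, with probability at least $1/2$, the cube $\Lambda_\ell$ contains a site with $\omega_v\ge1-\sigma/2$. At $\lambda_0$ this site recovers at rate at most $e^{-D\sigma/2}$. So, for large $D$, Lemma \ref{surv}(i) applies and gives $\lambda_c\le2\lambda_0$.

Let $\lambda\le4\lambda_0$. Sites with $\omega_v\le1-2\sigma$ recover at rate at least $e^{D\sigma}/4$. Suppose that all sites in the boxes within distance $1$ of a $0$-box $B$ are of this kind. As $D\to\infty$, the probability of a short move from $B\times[0,W_0)$ that lasts time $W_0$ or uses two arrows tends to zero. The remaining short moves use a single arrow of length $L_0$, and have probability at most $CL_0^{2d}W_0J(L_0)$. So $B$ is good for large $D$, and therefore
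\[
q_0\le2\sigma\|f\|_\infty(3L_0)^d .
\]
There are at most $C^s$ possible clusters of $s$ boxes with a given anchor, and each occurs with probability at most $q_0^{s/5^d}$. For $\sigma$ small, this gives the first claim.

For the second, consider the event that during $[0,1]$ every site of $U(S)$ has a recovery mark and no arrow leaves a site of $U(S)$. It shows that $X(S)\le-\log\pi(U(S),1)\le C'|S|$. \hfill\qedsymbol

\begin{thebibliography}{99}

\bibitem{BG} C. Bezuidenhout and G. Grimmett, \emph{The critical contact process dies out}, Ann. Probab. 18 (1990), 1462--1482.

\bibitem{BKKKL} J. Bourgain, J. Kahn, G. Kalai, Y. Katznelson and N. Linial, \emph{The influence of variables in product spaces}, Israel J. Math. 77 (1992), 55--64.

\bibitem{BDS} M. Bramson, R. Durrett and R. H. Schonmann, \emph{The contact process in a random environment}, Ann. Probab. 19 (1991), 960--983.

\bibitem{BR} T. Brox, \emph{A one-dimensional diffusion process in a Wiener medium}, Ann. Probab. 14 (1986), 1206--1218.

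\bibitem{CH} D. Cheliotis, \emph{Diffusion in random environment and the renewal theorem}, Ann. Probab. 33 (2005).

\bibitem{CDDS} X. Chen, V. Dagard, B. Derrida and Z. Shi, \emph{The critical behaviors and the scaling functions of a coalescence equation}, J. Phys. A 53 (2020), 195202.

\bibitem{CDHLS} X. Chen, B. Derrida, Y. Hu, M. Lifshits and Z. Shi, \emph{A max-type recursive model: some properties and open questions}, arXiv:1705.04787.

\bibitem{CEGM} P. Collet, J.-P. Eckmann, V. Glaser and A. Martin, \emph{Study of the iterations of a mapping associated to a spin glass model}, Comm. Math. Phys. 94 (1984), 353--370.

\bibitem{DR} B. Derrida and M. Retaux, \emph{The depinning transition in presence of disorder: a toy model}, J. Stat. Phys. 156 (2014), 268--290.

\bibitem{FI} D. S. Fisher, \emph{Critical behavior of random transverse-field Ising spin chains}, Phys. Rev. B 51 (1995), 6411--6461.

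\bibitem{FK} E. Friedgut and G. Kalai, \emph{Every monotone graph property has a sharp threshold}, Proc. Amer. Math. Soc. 124 (1996), 2993--3002.

\bibitem{HIV} J. Hooyberghs, F. Igl\'oi and C. Vanderzande, \emph{Strong disorder fixed point in absorbing-state phase transitions}, Phys. Rev. Lett. 90 (2003), 100601.

\bibitem{JU1} R. Juh\'asz, \emph{Infinite-disorder critical points of models with stretched exponential interactions}, arXiv:1406.3200.

\bibitem{JU2} R. Juh\'asz, \emph{Renormalization theory of disordered contact processes with heavy-tailed dispersal}, arXiv:2304.10139.

\bibitem{KL} A. Klein, \emph{Extinction of contact and percolation processes in a random environment}, Ann. Probab. 22 (1994), 1227--1251.

\bibitem{KI} I. A. Kov\'acs and F. Igl\'oi, \emph{Infinite-disorder scaling of random quantum magnets in three and higher dimensions}, Phys. Rev. B 83 (2011), 174207.

\bibitem{DMF} P. Le Doussal, C. Monthus and D. S. Fisher, \emph{Random walkers in one-dimensional random environments: exact renormalization group analysis}, Phys. Rev. E 59 (1999), 4795--4840.

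\bibitem{LI} T. M. Liggett, \emph{The survival of one-dimensional contact processes in random environments}, Ann. Probab. 20 (1992), 696--723.

\bibitem{LI2} T. M. Liggett, \emph{Stochastic Interacting Systems: Contact, Voter and Exclusion Processes}, Springer, 1999.

\bibitem{MS} L. M\'enard and A. Singh, \emph{Percolation by cumulative merging and phase transition for the contact process on random graphs}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 1189--1238.

\bibitem{MMHF} O. Motrunich, S.-C. Mau, D. A. Huse and D. S. Fisher, \emph{Infinite-randomness quantum Ising critical fixed points}, Phys. Rev. B 61 (2000), 1160--1172.

\bibitem{NV} C. M. Newman and S. B. Volchan, \emph{Persistent survival of one-dimensional contact processes in random environments}, Ann. Probab. 24 (1996), 411--421.

\bibitem{SV} B. Schapira and D. Valesin, \emph{Extinction time for the contact process on general graphs}, Probab. Theory Related Fields 169 (2017), 871--899.

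\bibitem{SI} Ya. G. Sinai, \emph{The limiting behavior of a one-dimensional random walk in a random medium}, Theory Probab. Appl. 27 (1982), 256--268.

\bibitem{VO} T. Vojta, \emph{Monte-Carlo simulations of the clean and disordered contact process in three dimensions}, arXiv:1209.1400.

\bibitem{VFM} T. Vojta, A. Farquhar and J. Mast, \emph{Infinite-randomness critical point in the two-dimensional disordered contact process}, arXiv:0810.1569.

\bibitem{VL} T. Vojta and M. Y. Lee, \emph{Nonequilibrium phase transition on a randomly diluted lattice}, arXiv:cond-mat/0511065.

\end{thebibliography}

\end{document}
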